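# The Tate conjecture for divisors on varieties with $h^{2,0}=1$, at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tate conjecture for divisors on every good reduction of a variety with $h^{2,0}=1$ that moves in a family with nonconstant period map. There is no condition on the prime or on the reduction of the family. In particular, the Birch–Swinnerton-Dyer conjecture holds for all elliptic curves of height one over global function fields of genus one.

## 1. Introduction

Let $Y$ be a connected smooth projective variety over an algebraically closed field of characteristic zero. We say that $Y$ has **moving periods** if $h^{2,0}(Y)=1$ and $Y$ is a fibre of a smooth projective family, over a smooth connected base, in which $F^2H^2_{\rm dR}$ is not horizontal. Over $\mathbb C$, this says that the period map is nonconstant.

**Theorem A.** *Let $R$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ whose residue field $k_0$ is finitely generated over $\mathbb F_p$. Let $\mathcal X/R$ be a smooth proper algebraic space with projective fibres, whose geometric generic fibre has moving periods. Then the special fibre $X_0$ satisfies the Tate conjecture for divisors: for every $\ell\ne p$, the map*
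$$\operatorname{Pic}(X_0)\otimes\mathbb Q_\ell\to H^2(X_{0,\bar k_0},\mathbb Q_\ell(1))^{\operatorname{Gal}(k_0^{\rm sep}/k_0)}$$
*is surjective.*

**Corollary B.** *The following hold in every characteristic $p>0$.*

1. *Every elliptic curve of height one over a global function field of genus one satisfies the Birch–Swinnerton-Dyer conjecture.*
2. *Every smooth projective surface over a finite field that has $p_g\le1$ and is not of general type satisfies the Tate conjecture.*
3. *Every smooth projective reduction, over a finitely generated field, of a projective hyperkähler variety with $b_2\geq4$ satisfies the Tate conjecture for divisors.*
4. *Consider a smooth projective family with geometrically connected fibres over a connected smooth $\mathbb Z$-scheme of finite type. Suppose that in characteristic zero it has $h^{2,0}=1$ and nonconstant period map. Then the fibre over every point of characteristic $p$ satisfies the Tate conjecture for divisors.*

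The height in (1) is the degree of the Hodge bundle of the minimal model.

### Previous results

For K3 surfaces the Tate conjecture is due to Nygaard, Ogus, Maulik, Charles, Madapusi Pera, Kim–Madapusi Pera and Ito–Ito–Koshikawa; see [MP15, KM]. In characteristic zero, Moonen [Mo] proved it for divisors on all varieties with moving periods. The best general results in characteristic $p$ were these.

- Hamacher–Yang–Zhao [HYZ] proved (4) for $p$ sufficiently large, with no effective bound in general. They proved (1) when $p\ge5$ and all geometric fibres are irreducible.
- Guo–Yang [GY] proved (1) for $p\ge11$, and for $p=5,7$ apart from three special cases. Their general theorem for surfaces requires $p\ge5$ and generic reducedness of a discriminant modulo $p$.
- Cases of (3) are due to Charles [Ch], Yang [Ya] and Fu–Huang–Li [FHL]. They require lower bounds on $p$, together with conditions on the polarization, deformation type or Hodge numbers of the reduction.

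Theorem A needs none of these restrictions. It concerns varieties that lift, and makes no claim about others.

### Method

The starting point is the mechanism that Lewis and Lyons [LL], following André, use for surfaces with $p_g=q=1$ and $K^2=2$ in characteristic zero. One finds a fibre carrying an extra divisor class and spreads that class through the cohomology by monodromy. This forces the Kuga–Satake correspondence to be arithmetic.

We run this mechanism on a $p$-adic analytic curve. We show that divisor classes on reductions can be continued analytically, even through regions of bad reduction (§4). On the Kuga–Satake side there is then a dichotomy. Either the classes continue to fibres where they become Hodge classes, or they generate a global local system. In the second case, fibres with extra divisors generate everything (§5).

The sheaf in §2 is a variant of one studied by Heuer [He]. The use of semistable sheaves on formal models follows Li [Li]. Theorem 7 is a mixed characteristic relative of the variational theorems of Morrow and Lazda–Pál [LP]. Special endomorphisms are used as in [MP15].

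### Conventions

In §§2–5, $K$ is a complete discretely valued field of characteristic zero, with uniformizer $\varpi$ and algebraically closed residue field $k$ of characteristic $p$. We fix an isomorphism $\bar K\simeq\mathbb C$. We freely replace $K$ by finite extensions and pass to geometric components.

Rigid spaces are separated, and their Berkovich spaces are locally affinoid. Smoothness and cohomology are meant in the rigid sense. A *point* is a classical point unless it is called a Berkovich point. The completed residue field of a Berkovich point $w$ is $\mathscr H(w)$. We write $\operatorname{NS}$ for the geometric Néron–Severi group.

## 2. Approximate line bundles

Let $Y$ be a smooth rigid space over a complete extension of $K$. Let $\mathcal O^{<}$ be the sheaf of functions $a$ with $|a|<|p|$ everywhere. Define $\mathcal G$ by
$$0\to\mathcal O^{<}\xrightarrow{\exp}\mathcal O^\times\to\mathcal G\to0 .$$
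The inclusion and $d\log$ map the complex $[\mathcal O^{<}\to\mathcal O^\times]$ to the de Rham complex. This gives a functorial homomorphism
$$c:H^1(Y,\mathcal G)_{\mathbb Q}\to H^2_{\rm dR}(Y)$$
extending the first Chern class. Let $\operatorname{pr}:H^2_{\rm dR}(Y)\to H^2(Y,\mathcal O)$ be the projection. For $Y$ projective over $K$, define the $\mathbb Q$-vector space
$$\Lambda(Y)\subset H^2_{\rm dR}(Y)\otimes\bar K$$
as the union of the images of $c$ over all finite extensions of $K$.

If $\alpha$ is a Čech 2-cocycle of units, an *$\alpha$-twisted sheaf* consists of sheaves on the members of the cover, with gluing maps that satisfy the cocycle condition up to $\alpha$. An $\alpha$-twisted line bundle exists exactly when $\alpha$ vanishes in $H^2(Y,\mathcal O^\times)$.

**Lemma 1.** *Let $Y$ be quasi-compact.*

(a) *The kernel of $\operatorname{pr}\circ c$ is the image of $\operatorname{Pic}(Y)_{\mathbb Q}$. For projective $Y/K$, therefore, $\Lambda(Y)\cap\ker(\operatorname{pr})=\operatorname{NS}(Y)_{\mathbb Q}$.*

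(b) *Let $e$ be a 2-cocycle with values in $\mathcal O^{<}$. Its class lies in the image of $\operatorname{pr}\circ c$ if and only if an $\exp(me)$-twisted line bundle exists for some $m\geq1$.*

*Proof.* Quasi-compactness gives $H^2(\mathcal O^{<})_{\mathbb Q}=H^2(\mathcal O)$. We obtain an exact sequence
$$\operatorname{Pic}(Y)_{\mathbb Q}\to H^1(\mathcal G)_{\mathbb Q}\to H^2(\mathcal O)\to H^2(\mathcal O^\times)_{\mathbb Q},$$
whose middle arrow is $\pm\operatorname{pr}\circ c$. Both statements follow, using GAGA in (a). ∎

**Lemma 2.** *Suppose that the projective variety $Y$ has a smooth proper formal model $\mathfrak Y$ with projective special fibre $Y_k$. Under the Berthelot–Ogus isomorphism, $\Lambda(Y)$ is the space of crystalline Chern classes of $\operatorname{NS}(Y_k)_{\mathbb Q}$. In particular, $\dim\Lambda(Y)=\rho(Y_k)$, and $\Lambda(Y)\otimes_{\mathbb Q}\bar K$ injects into de Rham cohomology.*

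*Proof.* We have $\operatorname{Pic}(\mathfrak Y/p^2)_{\mathbb Q}=\operatorname{Pic}(Y_k)_{\mathbb Q}$. Lifting transition functions to units $u_{ij}$ defines a map $\operatorname{Pic}(\mathfrak Y/p^2)\to H^1(Y,\mathcal G)$. Its composite with $c$ is represented, up to sign conventions, by $(\log\delta u,d\log u)$. This is the crystalline Chern class [BO, §3].

Conversely, let $\lambda\in\Lambda(Y)$. After scaling, $\operatorname{pr}\lambda$ is represented by a cocycle $e$ in $p^2\mathcal O_{\mathfrak Y}$, and $Y$ has an $\exp(e)$-twisted line bundle. Choose a coherent twisted model by extending lattices over one affine open at a time. Its double dual is invertible because $\mathfrak Y$ is regular. Its reduction modulo $p^2$ is an untwisted line bundle whose crystalline class projects to $\pm\operatorname{pr}\lambda$. By Lemma 1(a), $\lambda$ differs from a crystalline Chern class by an element of $\operatorname{NS}(Y)_{\mathbb Q}$. Line bundles on $Y$ extend to $\mathfrak Y$, so $\lambda$ is a crystalline Chern class.

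The last assertions follow from nondegeneracy of the intersection form on $\operatorname{NS}(Y_k)_{\mathbb Q}$ defined by an ample class. ∎

Let $X\to T$ be smooth and projective, with $T$ smooth. For $\xi\in H^1(X,\mathcal G)_{\mathbb Q}$, the class $c(\xi)$ lies in the de Rham cohomology of the total space. It therefore defines a horizontal section of the relative $H^2_{\rm dR}$. Its value at a Berkovich point $w$ is $c(\xi|_{X_w})$.

A horizontal section on a connected smooth space that vanishes at a Berkovich point is zero. Indeed, its zero locus then contains a classical point, where its Taylor series vanishes.

**Lemma 3.** *For a Berkovich point $w$ of $T$, every class in $H^1(X_w,\mathcal G)$ extends over a neighbourhood of $w$.*

*Proof.* Let $v$ be a Berkovich point of $X$. Germs of functions at $v$ have dense image in $\mathscr H(v)$, and $|u-1|<|p|$ is an open condition. So a unit on any affinoid domain containing $v$ agrees near $v$, as a section of $\mathcal G$, with a unit defined on a neighbourhood of $v$.

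Apply this to the finitely many domains of an admissible cover that contain $v$, and to their intersections. We find that every $\mathcal G$-torsor is trivial near $v$. We also find that the sheaf induced by $\mathcal G$ on the topological space $|X|$ has stalk
$$\mathscr H(v)^\times/\{u:|u-1|<|p|\}.$$
The same holds on $X_w$. Thus both groups $H^1$ can be computed topologically, and the sheaf on $|X|$ restricts to the sheaf on $|X_w|$. Now apply base change for the proper map $|X|\to|T|$. ∎

## 3. Parameter spaces for twisted line bundles

If $\alpha\equiv1\pmod\varpi$, the reduction of an $\alpha$-twisted sheaf on a formal scheme is an ordinary sheaf. The next lemma is Langton's argument [HL, §2.B] in this setting.

**Lemma 4.** *Let $\mathfrak Y$ be a projective formal $\mathcal O_K$-scheme with smooth connected generic fibre of dimension $d$, and let $\alpha\equiv1\pmod\varpi$. Every $\alpha$-twisted line bundle $\mathcal L$ on the generic fibre has an $\mathcal O_K$-flat coherent twisted model with Gieseker semistable reduction.*

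*Proof.* Start with any flat coherent model $F_0$. Write $\bar F_n=F_n/\varpi$. Given $0\neq E_n\subset\bar F_n$ with quotient $G_n$ nonzero and pure of dimension $d$, put $F_{n+1}=\ker(F_n\to G_n)$. There is an exact sequence
$$0\to G_n\to\bar F_{n+1}\to E_n\to0,\tag{1}$$
so the Hilbert polynomial of $\bar F_n$ is independent of $n$.

*Claim.* There is no infinite such sequence in which, for all large $n$, we have $E_{n+1}\cap G_n=0$ and the resulting injection $E_{n+1}\to E_n$ has cokernel of dimension at most $d-2$.

Suppose there were. The maps $G_n\to G_{n+1}$, induced by $\varpi$, are injective with the same cokernels. The $G_n$ therefore form an increasing chain in a fixed reflexive hull [HL, §1.1], and the chain stabilizes. After renumbering, $F_0/F_n$ is flat over $\mathcal O_K/\varpi^n$ with reduction $G_0$. These quotients define a flat coherent quotient $G$ of $F_0$ with nonzero kernel. The generic fibre of the kernel is a nonzero subsheaf of $\mathcal L$. Hence the generic fibre of $G$ has dimension less than $d$, contradicting flatness. This proves the claim.

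First take $E_n$ to be the largest subsheaf of dimension less than $d$. Then $E_{n+1}\cap G_n=0$, and the multiplicity of $E_n$ in dimension $d-1$ is eventually constant. By the claim, the process stops at a pure reduction. By (1), subsequent modifications preserve purity.

Let $\mu_j$ denote the reduced Hilbert polynomial with its terms of degree less than $j$ deleted. We proceed by descending induction on $j\le d-1$. Assume that $\bar F_0$ is $\mu_{j+1}$-semistable. As long as $\bar F_n$ is not $\mu_j$-semistable, let $E_n$ be its maximal destabilizing subsheaf for $\mu_j$. By (1),
$$\mu_j(E_{n+1})\le\mu_j(E_n),$$
with equality only if $E_{n+1}\cap G_n=0$. Consequently $\mu_j(E_n)-\mu_j(\bar F_0)=\beta_nt^j$, where the $\beta_n$ are positive, nonincreasing and have bounded denominators.

In an infinite sequence, $\beta_n$ and then the multiplicity of $E_n$ would become constant. We would get $\dim(E_n/E_{n+1})<j\le d-1$, contradicting the claim. The case $j=0$ proves the lemma. ∎

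Let $B$ be a smooth affinoid, and let $X\to B$ be smooth and projective with geometrically connected fibres of dimension $d$. Choose an affine formal model $\mathfrak B$, a projective model $\mathfrak X\to\mathfrak B$, and a finite affine cover of $\mathfrak X$. Let $e$ be a 2-cocycle with values in $p^2\mathcal O_{\mathfrak X}$. Every class in $H^2(X,\mathcal O)$ has a nonzero integer multiple represented in this way.

**Proposition 5.** *There are countably many smooth affinoids $Q$ with maps $Q\to B$ such that:*

(a) *Every point $b$ with $[e_b]\in\operatorname{pr}\Lambda(X_b)$ lies in the image of some $Q$.*

(b) *For each $Q$ there is $\xi\in H^1(X_Q,\mathcal G)_{\mathbb Q}$ with $\operatorname{pr}c(\xi)=[e]$.*

(c) *For each $Q$ and each map $T\to B$ from a connected smooth affinoid curve, either finitely many or all points of $T$ map into the image of $Q$.*

*Proof.* We construct one $Q$ for each integer $m\geq1$ and each Hilbert polynomial $P$ of degree $d$. Put $\alpha=\exp(me)$. A subscript $n$ denotes reduction modulo $\varpi^{n+1}$.

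*Construction.* On $\mathfrak X_n$, the cocycle $\alpha$ is killed by a power of $p$. By Gabber's theorem [dJ], its class comes from an Azumaya algebra. Twisted sheaves are then modules over that algebra. Flat families of them therefore form an algebraic stack, locally of finite type over $\mathfrak B_n$.

For $n=0$ this is the ordinary stack of coherent sheaves. Let $\mathcal M_0$ be the open substack of semistable sheaves with Hilbert polynomial $P$. It is of finite type and universally closed over $\mathfrak B_0$, by Langer's boundedness theorem and Langton's valuative criterion [La]. Let $\mathcal M_n$ be the corresponding open substack over $\mathfrak B_n$.

Choose a smooth surjection $Q_0\to\mathcal M_0$ with $Q_0$ affine. A smooth morphism from an affine scheme to an algebraic stack lifts across first order thickenings [St]. We obtain compatible smooth affine covers $Q_n\to\mathcal M_n$. They define an affine formal scheme $\mathfrak Q$, topologically of finite type over $\mathfrak B$, with a flat family of twisted sheaves. For now let $Q$ be its generic fibre.

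*Proof of (a).* By Lemmas 1 and 4, for some $m$ and $P$ the point $b$ lifts to a compatible system of points of the $\mathcal M_n$, over a finite extension of $\mathcal O_K$. By smoothness, this system lifts to $\mathfrak Q$.

*Proof of (c).* Each reduced irreducible component of $Q\times_BT$ either maps to a point or is flat over $T$. Flat maps of affinoids have quasi-compact open image [BL]. The image is thus a disjoint union $T_1\sqcup\Phi$, with $T_1$ quasi-compact open and $\Phi$ finite.

Choose a quasi-compact open $T_2\supset\Phi$ disjoint from $T_1$. Choose a flat formal model $\mathfrak T\to\mathfrak B$ of $T$ on which $T_1,T_2$ come from disjoint opens $W_1,W_2$.

Consider the $k$-points of $\mathfrak Q\times_{\mathfrak B}\mathfrak T$ that lift to a finite extension of $\mathcal O_K$. They are the $k$-points of a closed set, namely the special fibre of the $\mathcal O_K$-flat closure. By smoothness of the covers $Q_n\to\mathcal M_n$, whether a point lifts depends only on its image in $\mathcal M_0\times_{\mathfrak B_0}\mathfrak T_0$. This closed set therefore descends to that stack. By universal closedness, its image in $\mathfrak T_0$ is closed.

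That image is $W_1\cup\operatorname{sp}(\Phi)$. Removing $W_2$ shows that $W_1$ is closed. Since $\mathfrak T_0$ is connected, $T_1$ is empty or equals $T$.

*Proof of (b).* The universal sheaf on $X_Q$ is flat over $Q$, and $X_Q\to Q$ is smooth. The sheaf is therefore locally a perfect complex. On each connected component it has a constant rank $r$, which is positive because $\deg P=d$. Its determinant is an $\alpha^r$-twisted line bundle.

Finally, replace $Q$ by the disjoint union of a finite affinoid cover of a resolution of $Q_{\rm red}$. This leaves its image unchanged, and Lemma 1(b) gives $\xi$. ∎

## 4. Analytic continuation of divisor classes

Let $S$ be a smooth connected algebraic curve over $K$. Let $\pi:X\to S$ be smooth and projective with geometrically connected fibres, and write $\mathcal H$ for its relative $H^2_{\rm dR}$. After a finite étale cover of $S$, complex Hodge theory gives the following property, which we assume.

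**(N)** There is a $\mathbb Q$-space $N$ of global horizontal sections of $\mathcal H$ with $N_y\subset\operatorname{NS}(X_y)_{\mathbb Q}$ for all $y$, and with equality for all but countably many $y$.

Let $T$ be a smooth rigid space over $S$. A horizontal section $s$ of $\mathcal H$ on $T$ is **divisorial** if $s(y)\in\Lambda(X_y)$ at every point $y$.

**Lemma 6.** *Let $T$ be connected and $T\to S$ nonconstant. If $s$ is horizontal, divisorial on a nonempty open set, and $\operatorname{pr}s=0$, then $s\in N$.*

*Proof.* The open set has uncountable image in $S$. By Lemma 1(a) and (N), $s$ agrees with an element of $N$ at one point, hence everywhere. ∎

**Theorem 7 (identity principle).** *Let $T$ be a connected smooth rigid curve with a nonconstant map to $S$, and let $s$ be horizontal on $T$. If $s(y_0)\in\Lambda(X_{y_0})$ at one point, then $s$ is divisorial.*

*Proof.* Using chains of connected affinoids, we may assume that $T$ is affinoid. By Lemma 3, $s$ is divisorial near any point where its value lies in $\Lambda$.

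Apply Proposition 5 to a multiple of $\operatorname{pr}s$. A neighbourhood of $y_0$ has uncountably many points, so some $Q$ has infinite image. By (c), it maps onto $T$.

Discard the components of $Q$ that map to points. The images of the remaining components $Q_j$ are finitely many quasi-compact opens. They still cover $T$, because their union is closed and dense in the Berkovich topology.

By (b), $Q_j$ carries a divisorial section $s_j$ with $\operatorname{pr}s_j=\operatorname{pr}s$. Suppose the image of $Q_j$ contains a point where $s$ lies in $\Lambda$. Lemma 6 then gives $s-s_j\in N$, so $s$ is divisorial on that whole image. Connectedness of $T$ finishes the proof. ∎

Let $z$ be a Berkovich point of $S$ of type 2. An **end at $z$** is an open annulus whose skeleton tends to $z$ on one side. We shrink ends towards $z$ freely. The point $z$ has a basis of *simple* open neighbourhoods, each consisting of $z$, all but finitely many of the residue discs at $z$, and finitely many ends. A **chart at $z$** is a connected finite étale cover of a simple neighbourhood.

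**Proposition 8 (crossing a vertex).** *Let $s$ be divisorial on an end $\Omega$ at $z$. Suppose that $\operatorname{pr}s$ has bounded coordinates in an algebraic frame of $R^2\pi_*\mathcal O$ near $z$. Then some chart $U'$ at $z$ carries a divisorial section that equals $s$ on a connected component of the preimage of $\Omega$.*

*Proof.* Choose an affinoid neighbourhood $U$ of $z$ on which the frame is defined, and shrink $\Omega$ into $U$. After scaling, the frame is represented by cocycles $e_1,\dots,e_h$ as in §3, and $\operatorname{pr}s=\sum g_a[e_a]$ with $|g_a|\le1$.

Let $B$ be the product of $U$ and the closed unit polydisc with coordinates $t_a$. Apply Proposition 5 to $e=\sum t_ae_a$. Let $\gamma:\Omega\to B$ be the graph of $(g_a)$.

By (a), the image of some $Q$ contains $\gamma(y)$ for infinitely many $y$ in one closed subannulus. By (c), it contains $\gamma(y)$ for all points $y$ of $\Omega$. Being compact, it also contains the images of all Berkovich points of $\Omega$. Let $\xi$ be as in (b).

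Choose points $z_i$ on the skeleton of $\Omega$ tending to $z$, and Berkovich points $q_i$ of $Q$ above $\gamma(z_i)$. Let $q$ be a cluster point of the $q_i$. It lies above $z$. The fibre $Q_z$ is an affinoid over $\mathscr H(z)$. Its component through $q$ thus contains a point $q^*$ with $\mathscr H(q^*)/\mathscr H(z)$ finite.

By [Be, Theorem 3.4.1], there is a chart $U'\to U_1\subset U$ with a unique point $z'$ above $z$, and with $\mathscr H(z')=\mathscr H(q^*)$. After shrinking $U_1$, Lemma 3 extends $\xi|_{X_{q^*}}$ over $U'$. We get a divisorial section $s'$ on $U'$ with $s'(z')=c(\xi)(q^*)$.

The horizontal sections $s'$ and $c(\xi)$ therefore agree on a connected component of $Q\times_UU'$. The image of this component in $Q\times_UU_1$ is open and closed, and contains $q^*$. It thus contains $q$, and hence $q_i$ for arbitrarily large $i$.

It follows that $\operatorname{pr}(s'-s)$ vanishes at a Berkovich point of $U'$ above $z_i$. That point is not classical, so $\operatorname{pr}(s'-s)$ vanishes on its component of the preimage of the end. By Lemma 6, $s'-s\in N$ there. Subtract this element of $N$ from $s'$. ∎

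## 5. The transfer theorem

Let $V$ be a polarized rational variation of Hodge structure of weight zero on $S_{\mathbb C}$, with Hodge numbers $(1,n,1)$ and nonconstant period map. The next lemma is the argument of Green and Oguiso, recalled in [LL].

**Lemma 9.** *The parallel transports of rational Hodge classes in the fibres of $V$ span $V$.*

*Proof.* Trivialize $V$ on a small complex disc, and let $\omega(t)$ be a holomorphic generator of $V^{1,-1}$. Some real vector $\lambda$ satisfies $(\lambda,\omega(0))=0$ and $(\lambda,\omega(t))\not\equiv0$. Otherwise $\omega(t)$ would lie in the span of $\omega(0)$ and $\overline{\omega(0)}$. That plane has only two isotropic lines, so the period map would be constant.

By Rouché's theorem, every rational vector near $\lambda$ becomes a Hodge class somewhere in the disc. These vectors span $V$. ∎

Let $X\to S$ be a smooth projective family with geometrically connected fibres, and let $A\to S$ be an abelian scheme. Suppose that $V$ is embedded as a subvariation in $R^2\mathbb Q(1)$ of both families. By regularity of the Gauss–Manin connection, the associated maps of de Rham bundles are algebraic. We regard $\mathcal V=V_{\rm dR}$ as a horizontal subbundle of both $\mathcal H(X)$ and $\mathcal H(A)$ over $K$.

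**Theorem 10.** *If $A_x$ has good reduction, then $\Lambda(A_x)\cap\mathcal V_x\subset\Lambda(X_x)$.*

*Proof.* Replace $A$ by $(A\times A^\vee)^4$, pulling classes back from the first factor, and replace $S$ by a finite étale cover. We may then assume that $A$ is principally polarized with a full level structure of level at least 3 and prime to $p$. We may also assume (N) for both families.

**Step 0: a decomposition of the curve.** Choose a semistable model of the compactification $\bar S$ that maps to a smooth toroidal compactification of the Siegel moduli scheme. Arrange that $x$ and the points of $\bar S\setminus S$ specialize to distinct smooth points.

The Berkovich space of $S$ is then a disjoint union of finitely many *vertices*, one for each component of the special fibre, and of *tubes* $\Omega$, one for each closed point. Each tube is an open disc, an open annulus or a punctured open disc. The tube $\Omega_x$ containing $x$ is a disc.

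On the toroidal compactification, $H^1_{\rm dR}$ extends to a bundle with logarithmic connection. Over each complete local ring it has a horizontal filtration with two constant graded pieces and one piece equal to $H^1_{\rm dR}$ of an abelian scheme. See [FC, III.9 and VI.4] and [MP19, §1]. The latter piece has trivial connection on the residue polydisc [BO].

Thus $\mathcal H(A)$ is an iterated extension of trivial connections on every tube. On a disc it is trivial. On an annulus or punctured disc with coordinate $t$, it has a frame in which
$$\nabla=d+\nu\,dt/t,\qquad \nu\text{ constant and nilpotent}.$$
At a puncture, this is a frame of the algebraic extension of $\mathcal H(A)$ to $\bar S$. We need the following consequence.

$(*)$ *A horizontal section on a connected finite étale cover of an end of $\Omega$ comes from a horizontal section on $\Omega$, constant in this frame.*

Indeed, suppose $\nu s\neq0$, and choose $j$ maximal with $\nu^js\ne0$. Then $\nu^js$ is constant and $d(\nu^{j-1}s)=-\nu^js\,dt/t$. So $dt/t=dg$ for a function $g$ on the cover. On any connected affinoid, $t^{p^m}\exp(-p^mg)$ is then constant for large $m$. This makes $|t|$ constant, which is absurd. Hence $\nu s=0$ and $s$ is constant.

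For a tube or chart $T$, let $D(T)$ be the $\mathbb Q$-space of horizontal sections of $\mathcal V$ that are divisorial for $A$. Let $D'(T)$ be the subspace of those also divisorial for $X$. By Theorem 7, both conditions can be checked at one point. Call $T$ **bad** if $D'(T)\neq D(T)$.

Evaluation identifies $D(\Omega_x)$ with $\Lambda(A_x)\cap\mathcal V_x$. Suppose, for a contradiction, that $\Omega_x$ is bad.

**Step 1: sections on a bad tube cross its ends.** Suppose that $s\in D(\Omega)$ and $\operatorname{pr}s(y)=0$ at some point. By Lemma 1(a), $s(y)\in\operatorname{NS}(A_y)_{\mathbb Q}$. So $s(y)$ is a rational Hodge class of $V_y$. By the Lefschetz $(1,1)$ theorem, it lies in $\operatorname{NS}(X_y)_{\mathbb Q}$. Hence $s\in D'(\Omega)$.

Thus for $s\in D(\Omega)\setminus D'(\Omega)$, the section $\operatorname{pr}s$ of the algebraic line bundle $\operatorname{pr}\mathcal V$ has no zeros. A unit on an open annulus has absolute value $C|t|^m$. So $\operatorname{pr}s$ is bounded on each end at a vertex.

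If $\Omega$ is bad, such sections span $D(\Omega)$. Proposition 8, applied to $A$, therefore continues every $s\in D(\Omega)$ along every end to a section $s'$ on a chart $U'$. The continuation lies in $\mathcal V$, since it does so on an open set. By Theorem 7, $s'\in D'(U')$ exactly when $s\in D'(\Omega)$.

**Step 2: every tube is bad.** By Step 1, a vertex $z$ adjacent to a bad tube has a bad chart $U'$. Take $s'\in D(U')\setminus D'(U')$. By $(*)$ and Theorem 7, $s'$ induces an element of $D(\Omega)\setminus D'(\Omega)$ on every tube $\Omega$ adjacent to $z$. Since the special fibre is connected, all tubes are bad.

**Step 3: an algebraic local system.** On each tube let $\mathcal W_\Omega\subset\mathcal V$ be the horizontal subbundle spanned by $D'(\Omega)$.

At a vertex $z$, choose a Galois chart $U'\to U_z$ for which the span of $D'(U')$ has maximal rank. This span is Galois stable, so it descends to a horizontal subbundle $\mathcal W_z$ on $U_z$. Any two charts are dominated by a Galois chart. By maximality, $\mathcal W_z$ therefore contains, near $z$, the sections in $D'$ of every chart.

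Consider an end of a tube $\Omega$ at $z$. There, $(*)$ gives $\mathcal W_z\subset\mathcal W_\Omega$, and Steps 1 and 2 give the reverse inclusion. Each component of $U_z\cap\Omega$ contains such an end, so the two subbundles agree on $U_z\cap\Omega$.

Take the $U_z$ disjoint. Together with finitely many tubes they cover $S$, so the subbundles glue to a horizontal analytic subbundle $\mathcal W\subset\mathcal V$. Near a puncture, $\mathcal W$ is spanned by constant vectors in the frame of Step 0. It therefore extends to $\bar S$, and is algebraic by GAGA.

**Step 4: $\mathcal W=\mathcal V$.** Let $\lambda\in V_y$ be a rational Hodge class. It is a divisor class on both $A_y$ and $X_y$. If the tube $\Omega$ of $y$ is a disc, then $\lambda$ extends to an element of $D'(\Omega)$, so $\lambda\in\mathcal W_y$.

Otherwise, refine the model inside $\Omega$ so that the tube of $y$ becomes a disc. This does not change $\Omega_x$. The subbundle constructed from the refined model agrees with $\mathcal W$ on $\Omega_x$, and hence everywhere. Again $\lambda\in\mathcal W_y$.

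Over $\mathbb C$, the bundle $\mathcal W$ thus defines a local subsystem containing all Hodge classes of all fibres. Lemma 9 gives $\mathcal W=\mathcal V$.

Consequently $\dim_{\mathbb Q}D'(\Omega_x)\ge\operatorname{rank}V$. Lemma 2, applied to $A_x$, gives $\dim_{\mathbb Q}D(\Omega_x)\le\operatorname{rank}V$. So $\Omega_x$ is not bad, a contradiction. ∎

## 6. Proof of Theorem A

Call a class a *Tate class* if an open subgroup of the Galois group fixes it. By taking traces, it suffices to prove that $\rho(X_{0,\bar k_0})$ is at least the dimension of the space of Tate classes in $H^2(X_{0,\bar k_0},\mathbb Q_\ell(1))$. We may therefore replace $K_0=\operatorname{Frac}R$ by finite extensions.

Fix $\bar K_0\simeq\mathbb C$. Restricting the given family to a general curve through the given point, we get a smooth projective family $X\to S$ with nonconstant period map, and a point $x$ with $X_x=\mathcal X_{K_0}$. After a finite étale cover we have (N) and an orthogonal decomposition
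$$R^2\pi_*\mathbb Q(1)=N\oplus V,$$
where $V$ is as in §5 and carries a form of signature $(n,2)$.

### The Kuga–Satake family

Embed a monodromy-stable even lattice of $V$ in an even unimodular lattice $L$ of signature $(m,2)$, with orthogonal complement $M$ of rank at least 3. This is possible for large $m$ by Nikulin's embedding theorem.

Let $\mathscr S/\mathbb Z_{(p)}$ be the integral canonical model of the Shimura variety of $\operatorname{GSpin}(L)$, with a small level that is hyperspecial at $p$. We use the following facts, which hold for every $p$.

**(S1)** The scheme $\mathscr S$ is finite over a Siegel moduli scheme and carries an abelian scheme $\mathscr A$. The Betti, $\ell$-adic, de Rham and crystalline realizations of $\operatorname{End}(H^1(\mathscr A))$ have compatible summands $\mathbf L_?$ attached to $L$. See [KM] and [AGHM, §4].

**(S2)** An endomorphism is called *special* if its realizations lie in the $\mathbf L_?$. Over a connected base, this can be checked at one geometric point. The special quasi-endomorphisms at $t$ form a positive definite rational quadratic space $L(t)$, compatibly with realizations [AGHM, §4].

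**(S3)** At a point over $\bar{\mathbb F}_p$, let $I$ be the $\mathbb Q$-group of self-quasi-isogenies preserving the étale and crystalline Hodge tensors. Then $I_{\mathbb Q_\ell}$ is the centralizer in $\operatorname{GSpin}(\mathbf L_\ell)$ of a sufficiently divisible power of Frobenius [KMS].

After another finite étale cover of $S$, Borel's theorem gives an algebraic period map $\varphi:S\to\mathscr S_{\mathbb C}$ with $\varphi^*\mathbf L_B=V\oplus M_{\mathbb Q}$. The constant summand consists of special quasi-endomorphisms. Enlarge $K_0$ so that these data, and line bundles on $X_x$ representing $N$, are defined over it.

The resulting geometric isomorphism
$$\kappa:V_\ell\xrightarrow{\ \sim\ }M^\perp\subset\varphi^*\mathbf L_\ell$$
becomes Galois equivariant over a finite extension. To see this, use Lemma 9 to choose finitely many Hodge classes $\lambda_i\in V_{y_i}$ whose transports span $V$. Each is represented both by a rational divisor on $X_{y_i}$ and by a quasi-endomorphism of $\mathscr A_{\varphi(y_i)}$. Enlarge $K_0$ to define all of these. For $\sigma\in\operatorname{Gal}(\bar K_0/K_0)$, the morphism of geometric local systems ${}^\sigma\kappa-\kappa$ kills every $\lambda_i$, so it is zero.

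Since $X_x$ has good reduction, inertia acts trivially on $\mathbf L_{\ell,\varphi(x)}$. It therefore acts on $H^1(\mathscr A_{\varphi(x)})$ by scalars. After a finite extension it also acts unipotently, and hence trivially. By the Néron–Ogg–Shafarevich criterion and (S1), $\varphi(x)$ extends to an $R$-point of $\mathscr S$. Let $t$ be its reduction.

The next lemma and its proof are due to Madapusi Pera [MP15].

**Lemma 11.** *The space of Tate classes in $\mathbf L_{\ell,\bar t}$ is $L(\bar t)\otimes\mathbb Q_\ell$.*

*Proof.* First let $k_0$ be finite. Frobenius is semisimple, so the space $\Theta$ of Tate classes is nondegenerate. It contains $M$, so $\dim\Theta\ge3$. The connected group $\operatorname{GSpin}(\Theta)$ acts irreducibly on $\Theta$ and commutes with a power of Frobenius. By (S3), it preserves the nonzero subspace $L(\bar t)\otimes\mathbb Q_\ell$. That subspace is therefore $\Theta$.

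In general, enlarge $k_0$ so that all Tate classes are invariant. Spread $t$ out over a normal connected variety over a finite field, and choose a closed point $u$. By (S2),
$$L(t)=\operatorname{End}^0(\mathscr A_t)\cap L(\bar u)\subset\operatorname{End}^0(\mathscr A_{\bar u}).$$
An invariant class lies in $\operatorname{End}^0(\mathscr A_t)\otimes\mathbb Q_\ell$ by the theorem of Tate, Zarhin and Mori. It lies in $L(\bar u)\otimes\mathbb Q_\ell$ by the first case. Intersections commute with extension of scalars, so the lemma follows. ∎

### Conclusion

Let $L_0$ be the orthogonal complement of $M$ in $L(\bar t)$. By Lemma 11, the equivariance of $\kappa$, and smooth proper base change, the Tate classes of $X_0$ have dimension $\dim N+\dim L_0$.

Choose a complete discretely valued extension $K/K_0$ with residue field $\bar k_0$. Our algebraic data descend to a countable subfield of $\bar K_0$. Choose $\bar K\simeq\mathbb C$ to agree with the earlier isomorphism on that subfield.

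Put $A=\varphi^*(\mathscr A\times\mathscr A^\vee)$. The Poincaré bundle $\mathcal P$ gives an embedding
$$\operatorname{End}(H^1(\varphi^*\mathscr A))\hookrightarrow H^2(A)(1)$$
in each realization. It sends an endomorphism $f$ to $c_1((f\times1)^*\mathcal P)$. In particular, $V$ embeds in the cohomology of $A$.

For $f\in L_0$, the crystalline realization lies in $\mathbf L_{\rm crys}$ and is orthogonal to $M$. By (S1), the Berthelot–Ogus isomorphism carries it into $\mathcal V_x$. Lemma 2 and Theorem 10 now give
$$L_0\hookrightarrow\Lambda(A_x)\cap\mathcal V_x\subset\Lambda(X_x).$$

The formal completion of $\mathcal X_{\mathcal O_K}$ is a formal scheme, since its special fibre is a scheme. It is a smooth proper model of $X_x$. Also $N_x\subset\Lambda(X_x)$ and $N_x\cap\mathcal V_x=0$. Applying Lemma 2 once more, we obtain
$$\rho(X_{0,\bar k_0})=\dim\Lambda(X_x)\ge\dim N+\dim L_0 .$$
This proves Theorem A. ∎

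## 7. Proof of Corollary B

**(1)** Let $C/\mathbb F_q$ be the base curve. The Hodge bundle has degree one, so it is $\mathcal O(o)$ for a point $o\in C(\mathbb F_q)$. Since $H^1(C,\mathcal O(io))=0$ for $i\geq1$, the minimal Weierstrass model has a global equation
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in H^0(C,\mathcal O(io)).$$
Its singularities are rational double points.

The choices of a Weierstrass equation for $(C,o)$ and of the sections $a_i$ are parametrized by an irreducible smooth $\mathbb Z$-scheme. In characteristic zero, a dense open subset parametrizes smooth projective surfaces with $p_g=q=1$. Their period map is nonconstant, and in fact dominant [EGW].

The $W(\mathbb F_q)$-lifts of our parameter are Zariski dense in the generic fibre, so one lies in this open subset. By Artin's theorem [Ar], a flat family of surfaces with rational double points over a complete discrete valuation ring has, after a finite extension, a simultaneous resolution in algebraic spaces. Theorem A applies to this resolution. It proves the Tate conjecture for the minimal elliptic surface, which implies the full Birch–Swinnerton-Dyer conjecture [KT].

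**(2)** We may extend the field and pass to a minimal model. For Kodaira dimension at most zero, the result follows from the classification and the known cases of abelian and K3 surfaces. Quasi-elliptic surfaces are uniruled and satisfy the conjecture.

There remains an elliptic surface $Y$ over a curve of genus $g$. The Tate conjecture for $Y$ is equivalent to that for its Jacobian fibration, whose height is $h=\chi(\mathcal O_Y)$; see [LLR] and [CD, Chapter 5]. We have
$$0\le h=1-h^1(\mathcal O_Y)+p_g\le2-g.$$
If $h=0$, the Jacobian fibration is isotrivial. It is then dominated by a product of curves, and Tate's theorem applies. Otherwise $(g,h)$ is $(0,1)$, $(0,2)$ or $(1,1)$. These give a rational surface, a K3 surface and case (1), respectively.

**(3)** The polarized deformation space in characteristic zero has dimension $b_2-3\geq1$. By local Torelli, the variety has moving periods.

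**(4)** By smoothness, every point of characteristic $p$ lifts to a Cohen ring of its residue field. Apply Theorem A to the pulled back family. ∎

## References

- [AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).
- [Ar] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974).
- [Be] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
- [BL] S. Bosch, W. Lütkebohmert, *Formal and rigid geometry II*, Math. Ann. 296 (1993).
- [BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).
- [CD] F. Cossec, I. Dolgachev, *Enriques Surfaces I*, Birkhäuser, 1989.
- [Ch] F. Charles, *The Tate conjecture for K3 surfaces over finite fields*, Invent. Math. 194 (2013).
- [dJ] A. J. de Jong, *A result of Gabber*, preprint.
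- [EGW] P. Engel, F. Greer, A. Ward, *Periods of elliptic surfaces with $p_g=q=1$*, Forum Math. Sigma (2024).
- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
- [FHL] L. Fu, X. Huang, Z. Li, *Supersingular Tate conjecture for irreducible symplectic varieties of known types: I*, arXiv:2609.38801.
- [GY] H. Guo, Z. Yang, *The Tate conjecture for surfaces of geometric genus one—embracing singularities*, arXiv:2501.18541.
- [He] B. Heuer, *Line bundles on perfectoid covers: case of good reduction*, arXiv:2105.05230.
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
- [HYZ] P. Hamacher, Z. Yang, X. Zhao, *On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics*, arXiv:2207.11904.
- [KM] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma 4 (2016).
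- [KMS] M. Kisin, K. Madapusi Pera, S. W. Shin, *Honda–Tate theory for Shimura varieties*, Duke Math. J. 171 (2022).
- [KT] K. Kato, F. Trihan, *On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$*, Invent. Math. 153 (2003).
- [La] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).
- [Li] S. Li, *On rigid varieties with projective reduction*, J. Algebraic Geom. 29 (2020).
- [LL] P. Lewis, C. Lyons, *Some results on surfaces with $p_g=q=1$ and $K^2=2$*, arXiv preprint (2015).
- [LLR] Q. Liu, D. Lorenzini, M. Raynaud, *Néron models, Lie algebras, and reduction of curves of genus one*, Invent. Math. 157 (2004).
- [LP] C. Lazda, A. Pál, *Cycle classes in overconvergent rigid cohomology and a semistable Lefschetz $(1,1)$ theorem*, arXiv:1701.05017.
- [Mo] B. Moonen, *On the Tate and Mumford–Tate conjectures in codimension one for varieties with $h^{2,0}=1$*, Duke Math. J. 166 (2017).
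- [MP15] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).
- [MP19] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. ÉNS 52 (2019).
- [St] *The Stacks Project*, More on Morphisms of Stacks, section "Lifting affines".
- [Ya] Z. Yang, *On irreducible symplectic varieties of $\mathrm{K3}^{[n]}$-type in positive characteristic*, arXiv:1911.05653.
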